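# One hidden layer is hard to learn without noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the standard Learning with Errors (LWE) assumption, we prove that one-hidden-layer ReLU networks with bounded weights and biases cannot be learned in polynomial time from standard Gaussian inputs with exact labels. This holds for improper learners, for constant error, and even if every example comes with the exact gradient. Previous cryptographic lower bounds needed label noise or a second hidden layer.

## 1. Introduction

Let $\mathcal C_{d,k}$ be the class of functions on $\mathbb R^d$ of the form
$$F(x)=\sum_{i=1}^k \varepsilon_i\,[w_i\cdot x+b_i]_+,\qquad \varepsilon_i=\pm1,\quad |w_i|\le1,\quad |b_i|\le 1 .$$
A *learner* receives examples $(x,F(x))$ with $x\sim\mathcal N(0,I_d)$. With probability $2/3$ it must output a hypothesis $\hat F$, of any form, with $\mathbb E(\hat F-F)^2\le 0.01$. Examples are exact: the learner may read as many binary digits as its running time allows. That time includes the time to evaluate $\hat F$.

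The bound on the weights matters, because huge weights simulate threshold gates and reduce the question to a Boolean one.

### Previous results

**Exact labels, more layers.** Daniely and Vardi [DV] proved hardness for three hidden layers, assuming local pseudorandom generators. Chen, Gollakota, Klivans and Meka [CGKM] reached two hidden layers, both under Learning with Rounding and for statistical query (SQ) algorithms. They left one hidden layer open. Later results concern smoothed depth-three networks [DSV] and two hidden layers on a finite grid [Q].

**One hidden layer, noisy labels.** Song, Zadik and Bruna [SZB] proved hardness with small adversarial noise. Li, Zadik and Zampetakis [LZZ] proved it with inverse-polynomial Gaussian noise. Under a stronger lattice assumption they reached noise $2^{-d^\eta}$ for $\eta<1/2$, and they identified exponentially small noise as the remaining case. This gap is substantial: without noise, lattice reduction learns the cosine neurons of [SZB] in polynomial time.

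**Restricted algorithms.** Correlational SQ lower bounds for one hidden layer appear in [GGJKK, DKKZ], and general SQ bounds for multi-index models in [DIKR]. Such bounds do not exclude lattice algorithms.

**Algorithms.** Networks without biases can be learned in time $(dk/\epsilon)^{O(k)}$ [DK], and in polynomial time if their output weights are also positive [DDWZ, Z]. General networks can be learned in polynomial time from membership queries [CKM].

### New results

The problem $\mathrm{LWE}(m,q)$ is to distinguish uniform samples in $\mathbb Z_q^{m+1}$ from samples $(a,a\cdot s+e)$. Here $a$ and the fixed secret $s$ are uniform in $\mathbb Z_q^m$, and $e$ is $\mathcal N(0,m)$ rounded to an integer. We use two standard assumptions.

- *Polynomial LWE:* for primes $q=m^{O(1)}$, no polynomial-time algorithm has inverse-polynomial advantage. By Regev [R], this holds unless GapSVP can be approximated within a polynomial factor in quantum polynomial time.
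- *Subexponential LWE:* for some $\gamma\in(0,1)$ and primes $q=\Theta(2^{m^\gamma})$, no algorithm has time $2^{m^\gamma}$ and advantage $2^{-m^\gamma}$.

**Theorem 1.**

1. Under polynomial LWE, for every constant $\epsilon>0$, the class $\mathcal C_{d,d^\epsilon}$ has no polynomial-time learner. Even error $\operatorname{Var}F-1/\mathrm{poly}(d)$ is unattainable on the hard instances.
2. Under subexponential LWE, learning $\mathcal C_{d,d}$ takes time $2^{d^{\Omega(1)}}$. For some constant $K$, the class $\mathcal C_{d,(\log d)^K}$ has no polynomial-time learner.
3. Unconditionally, an SQ learner for $\mathcal C_{d,d^{21}}$ needs $2^{\Omega(d)}$ queries or tolerance $2^{-\Omega(d)}$.

All three statements hold even if each example includes $\nabla F(x)$.

Theorem 1 follows from a pseudorandomness statement. Identify an affine function $\ell(x)=g\cdot x+c$ with the vector $(g,c)$. For $F=\sum_i\varepsilon_i[\ell_i]_+$, the *local piece* at $x$ is
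$$J_F(x)=\sum_i\varepsilon_i\mathbf 1[\ell_i(x)>0]\,\ell_i .$$
Together with $x$, it determines $F(x)$ and $\nabla F(x)$. Let $P_F$ be the law of $(x,J_F(x))$ for standard Gaussian $x$.

**Theorem 2.** There is a constant $C$ such that the following holds for all large $n$. There are a polynomial-time samplable random network $F\in\mathcal C_{n,n^{21}}$, with coefficients in $2^{-4n}\mathbb Z$, and a fixed distribution $Q$ on pairs $(x,J)$ with these properties.

(a) Under $Q$, with probability $1-2^{-\Omega(n)}$, the value $J(x)$ is within $2^{-n}$ of a variable $Y$ that is independent of $x$. This variable is $O(1)$-subgaussian and has variance $\frac1{18\pi}+o(1)$.

(b) Let $m=\lfloor\sqrt n/2\rfloor$ and $N\ge n$, and let $q$ be a prime with $N^C\le q\le2^m$. Suppose a time-$N$ algorithm distinguishes samples of $P_F$ from samples of $Q$ with advantage $1/N$, on average over $F$. Then $\mathrm{LWE}(m,q)$ can be solved in time $N^{O(1)}$ with advantage $N^{-O(1)}$.

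(c) Every measurable $f$ with values in $[0,1]$ satisfies $\mathbb E_F\,|\mathbb E_{P_F}f-\mathbb E_Qf|\le2^{-\Omega(n)}$.

The construction uses biases and output weights of both signs. We make no claim about networks without biases. We have not optimized the exponent 21.

### The idea

Diakonikolas, Gao, Kane, Lafferty and Pensia [DGKLP] prove an SQ lower bound for noiseless linear regression with contamination. Their idea is that a *discrete* Gaussian is permitted by the noiseless model but is indistinguishable from *continuous* Gaussian noise. The noiseless problem therefore inherits the hardness of a noisy one.

In our problem there is no contamination, so the network must produce the discrete Gaussians itself. We sum periodic ridge functions $\alpha_t\phi(w_t\cdot x)$ with secret directions and slowly decreasing amplitudes. The slope of $\phi$ at a random point is a discrete Gaussian.

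Suppose the terms after term $t$ already look like Gaussian noise in the gradient, with a covariance deficit in direction $w_t$. We show that term $t$ fills this deficit undetectably. The resulting larger noise then hides term $t-1$. The induction starts at an exponentially small scale, where bounded weights suffice to implement step functions.

We also borrow periodic ridge functions from [SZB, LZZ], the passage from LWE to Gaussian inputs from [GVV], covariance compensation from [P], the rounding argument of [BPR], and the shifting of LWE samples to obtain key-dependent messages from [ACPS].

## 2. Conventions and the source of pseudorandomness

Write $\mathbb T=\mathbb R/\mathbb Z$. A quantity is *tiny* if it is $2^{-\Omega(n)}$, uniformly over all secret keys. Write $X\simeq X'$ if the total variation distance is tiny. Gaussian terms in a formula are independent, and $V,V_1,V_2,\dots$ are independent and uniform on $[-1,1]$.

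Algorithms compute real quantities to $\mathrm{poly}(n)$ bits and generate further digits of $x$ on demand. Comparisons with breakpoints involve variables of density at most $2^{O(n)}$, so finite precision causes only tiny errors.

Fix $\beta\in(0,1/2)$. The *keyed source* draws $r\in\{0,1\}^n$ uniformly, once. It then outputs samples
$$(a,b)=(a,\ r\cdot a+\eta)\in\mathbb T^n\times\mathbb T,$$
with $a$ uniform and $\eta$ uniform on $[-\beta,\beta]$. The *null source* outputs uniform pairs. The next lemma is the argument of [GKPV].

**Lemma 3.** Let $m=\lfloor\sqrt n/2\rfloor$ and let $q\le 2^m$ be prime. An algorithm that distinguishes the two sources with $M$ samples and advantage $\epsilon$ yields, with polynomial overhead, an algorithm for $\mathrm{LWE}(m,q)$ with advantage at least
$$\frac{\epsilon-O(Mn^2/(q\beta))-\text{tiny}}{2n+1}.$$

*Proof.* Shifting $\eta$ by $t$ costs at most $|t|/\beta$ in total variation. Write the $M$ vectors $a$ as the rows of $(X+\Xi)/q$, with $X$ uniform in $\mathbb Z_q^{M\times n}$ and $\Xi$ uniform in $[0,1)^{M\times n}$. Drop the term $\Xi r/q$, so that $b=Xr/q+\eta$. Then proceed as follows.

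1. Using LWE once per column, replace $X$ by $X_1X_2+E$. Here $X_1\in\mathbb Z_q^{M\times m}$ and $X_2\in\mathbb Z_q^{m\times n}$ are uniform, and $E$ consists of LWE errors.
2. In $b=(X_1X_2r+Er)/q+\eta$, replace $Er$ by a fresh error vector $e$. This shifts each coordinate by $O(n^2/q)$ in expectation.
3. Since $q^m\le2^{n/4}$, the leftover hash lemma gives $(X_2,X_2r)\simeq(X_2,s)$ with $s$ uniform.
4. Using LWE once, replace $X_1s+e$ by a uniform vector. Now $b$ is within $O(M/(q\beta))$ of uniform and is independent of the matrix.
5. Undo step 1.

LWE was used $2n+1$ times. ∎

An *experiment* draws independent uniform keys once and then produces i.i.d. samples. We call two experiments *linked* if there is a sampler with the following properties.

- It may use all keys except one, called $r$. Each trial consumes one source sample and either rejects or gives an output.
- For all key values, its output measure under the source with key $r$ is one half of the first experiment's sample law. Under the null source it is one half of the second's. Both statements hold up to total variation error $\beta\,\mathrm{poly}(n)+\text{tiny}$.
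- A trial can be implemented to the same accuracy in time $\mathrm{poly}(n,1/\beta)$.

A link is preserved if both experiments are post-processed by the same efficient randomized map that does not use $r$.

To *lift* $a\in\mathbb T^n$, draw $x$ from $\mathcal N(0,I_n)$ conditioned on $nx\equiv a\pmod 1$. This can be done coordinate by coordinate. By Poisson summation, a Gaussian with standard deviation at least $n$ has density $1\pm\text{tiny}$ modulo 1. Hence the lift of a uniform $a$ is $\simeq\mathcal N(0,I_n)$.

**Lemma 4.** Let $p$ be known, with $|p+nr|\ge n$ for all $r$. Let $\Theta$ be an efficiently computable step function on $\mathbb T$ with $\mathrm{poly}(n)$ jumps. Then $(x,\Theta((p+nr)\cdot x))$ is linked to $(x,\Theta(u'))$, where $u'$ is uniform and independent of $x$.

*Proof.* Lift $a$ to $x$. With probability $1/2$, output $(x,\Theta(p\cdot x+b))$. Under the keyed source, $p\cdot x+b\equiv(p+nr)\cdot x+\eta$. The noise matters only within distance $\beta$ of a jump. Under the null source the argument is uniform and independent of $x$. ∎

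## 3. A wave with discrete Gaussian slopes

Let $\mathcal D$ be the distribution on $\{s\in(\mathbb Z+\frac12)/n:\ |s|<n\}$ with $\mathcal D(s)\propto e^{-s^2/2}$.

For a vector $\xi$ with $|\xi|<1$, let $K_\xi(s,\cdot)$ be the density of $s\xi+\mathcal N(0,I-\xi\xi^\top)$ with respect to $\mathcal N(0,I)$. If $s$ were standard normal, the resulting vector $z$ would be standard normal, and $s$ given $z$ would be $\mathcal N(\xi\cdot z,1-|\xi|^2)$. Bayes' rule therefore gives
$$K_\xi(s,z)=\frac{1}{\sqrt{1-|\xi|^2}}\exp\left(\frac{s^2}2-\frac{(s-\xi\cdot z)^2}{2(1-|\xi|^2)}\right).\tag{1}$$

**Lemma 5.** If $|\xi|\le0.9$ and $|\xi\cdot z|\le n/2$, then $\mathbb E_{s\sim\mathcal D}K_\xi(s,z)=1\pm\text{tiny}$.

*Proof.* By (1), $(2\pi)^{-1/2}e^{-s^2/2}K_\xi(s,z)$ is a normal density in $s$ with mean $\xi\cdot z$ and variance in $[0.19,1]$. By Poisson summation, its sum over $(\mathbb Z+\frac12)/n$ is $n(1\pm e^{-\Omega(n^2)})$. The terms with $|s|\ge n$ contribute $e^{-\Omega(n^2)}$. Divide by the same estimate for $\xi=0$. ∎

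**Lemma 6.** There is an efficiently computable, continuous, 1-periodic, piecewise linear function $\phi:\mathbb R\to[-H,H]$ with the following properties. It has $O(n^4)$ pieces per period, $\phi(0)=-H$, and $H=(8\pi)^{-1/2}+o(1)$. Its slope $\psi=\phi'$ takes values in the support of $\mathcal D$. If $f$ is entire and $|f|\le2$ on the unit disc, then for every $s$ in that support,
$$\int_0^1f(\phi(u)/H)\,\mathbf 1[\psi(u)=s]\,du=\mathcal D(s)\,\mathbb Ef(V)\pm\text{tiny}.\tag{2}$$

*Proof.* Let $\mu=\mathbb E_{\mathcal D}|s|=\sqrt{2/\pi}+o(1)$. Partition $[0,1)$ into intervals $I_s$, one for each of the $n^2$ positive slopes, with lengths $|I_s|=2s\mathcal D(s)/\mu$.

Assign a slope $s(v)$ to each height $v=\tanh\vartheta\in(-1,1)$. If $|\vartheta|\le n$, let $s(v)$ be the $s$ for which $n\vartheta\bmod1\in I_s$. Otherwise let $s(v)=1/(2n)$. This function has $O(n^4)$ pieces.

Put $G(\vartheta)=f(\tanh\vartheta)\operatorname{sech}^2\vartheta$. On the strip $|\operatorname{Im}\vartheta|\le\pi/4$ we have $|\tanh\vartheta|\le1$ and $|\operatorname{sech}\vartheta|^2\le2/\cosh(2\operatorname{Re}\vartheta)$. Shifting the contour gives $|\widehat G(\omega)|\le2\pi e^{-\pi^2|\omega|/2}$. By Poisson summation, uniformly in $y$,
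$$\frac1n\sum_{i\in\mathbb Z}G\Big(\frac{i+y}n\Big)=\int_{\mathbb R} G\pm\text{tiny}=2\,\mathbb Ef(V)\pm\text{tiny}.$$
Integrate over $y\in I_s$. The heights with $|\vartheta|>n$ have tiny measure, so
$$\int_{\{s(v)=s\}}f(v)\,dv=2|I_s|\,\mathbb Ef(V)\pm\text{tiny}.\tag{3}$$

Define $H$ by $H\int_{-1}^1dv/s(v)=1/2$. By (3) with $f=1$, the integral is $2/\mu\pm\text{tiny}$. Thus $H=\mu/4\pm\text{tiny}$.

On $[0,\frac12]$, let $\phi$ rise from $-H$ to $H$, with slope $s(v)$ at height $Hv$. The choice of $H$ makes this take time exactly $\frac12$. Extend by $\phi(1-u)=\phi(u)$ and periodicity. Since $du=H\,dv/s(v)$ on the rising part, the left side of (2) is $H/|s|$ times the integral (3) for $|s|$. This proves (2). ∎

## 4. Gaussian noise absorbs a secret wave

The gradient of a ridge function points along its secret direction, so a reduction cannot compute it. The next lemma simulates a noisy version of the gradient without knowing the secret.

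**Lemma 7.** Let $p,\xi_0,\dots,\xi_n\in\mathbb R^n$ be known. Suppose that $|p+nr|\ge n$ for all $r$, and that
$$|\xi_0|+n^2\sum_{i=1}^n|\xi_i|=O(n^{-4}).$$
Put $\xi=\xi_0+\sum_i(-1)^{r_i}\xi_i$, $\ u=(p+nr)\cdot x$ and $\theta=n^{-4}$. Then the experiment
$$\Big(x,\ \ \theta\phi(u)/H+\mathcal N(0,1),\ \ \psi(u)\xi+\mathcal N(0,I-\xi\xi^\top)\Big)$$
is linked to the experiment
$$\big(x,\ \ \theta V+\mathcal N(0,1),\ \ \mathcal N(0,I)\big).$$

*Proof.* Write a sample as $(x,z)$ with $z=(z_0,z')$. Let $\Gamma(v)=\exp(\theta vz_0-\theta^2v^2/2)$. With respect to the standard Gaussian measure on $(x,z)$, the two laws have densities
$$L_r(u,z)=\Gamma(\phi(u)/H)\,K_\xi(\psi(u),z')\qquad\text{and}\qquad\bar L(z)=\mathbb E\,\Gamma(V).$$
We may restrict to $|z|\le n$, since the complement has tiny mass under all three measures. Then $\Gamma=1+O(n^{-3})$ on the unit disc.

*Step 1: expand in the key.* For $S\subseteq[n]$ let $\chi_S(r)=(-1)^{\sum_{i\in S}r_i}$. For a function $f=\sum_S\hat f(S)\chi_S$ of the key, define
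$$\|f\|=\sum_Sn^{2|S|}|\hat f(S)|.$$
This norm is submultiplicative, because $|S\triangle S'|\le|S|+|S'|$. The hypothesis gives $\|\xi\cdot z'\|=O(n^{-3})$ and $\||\xi|^2\|=O(n^{-8})$. By (1),
$$\log K_\xi(s,z')=-\tfrac12\log(1-|\xi|^2)+\frac{2s\,\xi\cdot z'-(\xi\cdot z')^2-s^2|\xi|^2}{2(1-|\xi|^2)}.$$
Expanding in power series gives $\|K_\xi(s,z')-1\|=O(n^{-2})$ for $|s|\le n$. Hence $\|L_r-1\|=O(n^{-2})$.

Let $\nu(S)=n^{-2|S|}(1+n^{-2})^{-n}$, a product distribution on subsets. We have shown that
$$L_r(u,z)=1+\sum_Sc_S(u,z)\chi_S(r),\qquad |c_S|\le O(n^{-2})\,\nu(S).\tag{4}$$
On each linear piece of $\phi$, only the factor $\Gamma$ varies. So $u\mapsto c_S(u,z)$ has total variation $O(n^4)\nu(S)$ on $\mathbb T$.

Applying (2) with $f=\Gamma$, and then Lemma 5, gives for every $r$
$$\int_0^1L_r(u,z)\,du=\bar L(z)\pm\text{tiny}.\tag{5}$$

*Step 2: expand in $u$.* For a function $c$ on $\mathbb T$, let
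$$A_jc(u)=2^{-j}\sum_{i=0}^{2^j-1}c(u+i2^{-j}),\qquad D_j=A_{j-1}-A_j.$$
Then $D_jc(u)=\frac12\big(A_{j-1}c(u)-A_{j-1}c(u+2^{-j})\big)$. It follows that $\sup|D_jc|\le\sup|c|$ and
$$D_jc(u+2^{-j})=-D_jc(u).\tag{6}$$
Also $\sum_{j=1}^nD_jc=c-A_nc$. The Riemann sum $A_nc$ differs from $\int c$ by at most $2^{-n}$ times the total variation of $c$. Combining this with (4) and (5),
$$\bar L(z)+\sum_S\sum_{j=1}^n\chi_S(r)\,D_jc_S(u,z)=L_r(u,z)\pm\text{tiny}.\tag{7}$$

*Step 3: the sampler.* Given a source sample $(a,b)$, do the following.

1. Draw a standard Gaussian $z$ conditioned on $|z|\le n$, a set $S\sim\nu$, and a uniform $j\in[n]$.
2. Lift $a-2^{-j}\mathbf 1_S$ to $x$.
3. Output $(x,z)$ with probability
$$\frac12\Big(\bar L(z)+\frac n{\nu(S)}\,D_jc_S(p\cdot x+b,\ z)\Big).\tag{8}$$

By (4), this probability is $\frac12+O(1/n)$. The shifted vector in step 2 is uniform for every $S$ and $j$. So $x$ is independent of $(z,S,j)$, and at tiny cost we treat it as standard Gaussian.

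Under the null source, $b$ is independent and uniform, and $D_jc_S$ has mean zero. Given $(x,z)$, the acceptance probability is therefore $\bar L(z)/2$.

Under the keyed source,
$$p\cdot x+b\equiv u+2^{-j}\sum_{i\in S}r_i+\eta .$$
By (6),
$$D_jc_S(p\cdot x+b,z)=\chi_S(r)\,D_jc_S(u+\eta,z).$$
The variable $u\bmod 1$ has density at most 2. By the total variation bound on $c_S$, dropping $\eta$ changes (8) by $O(n^5\beta)$ in expected absolute value. After dropping it, average over $S$ and $j$. By (7), the acceptance probability given $(x,z)$ is $L_r(u,z)/2\pm\text{tiny}$, as required.

*Step 4: running time.* Since $\Pr[|S|\ge i]\le n^{-i}$, we may reject whenever $n^{|S|}>1/\beta$, at cost at most $\beta$. Otherwise $\nu(S)\ge\beta^2/2$. For uniform $r'\in\{0,1\}^n$ and uniform $i\in\{0,\dots,2^j-1\}$,
$$D_jc_S(u,z)=\mathbb E\Big[\chi_S(r')\big(L_{r'}(u+i2^{1-j},z)-L_{r'}(u+i2^{-j},z)\big)\Big].$$
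This quantity and $\bar L(z)$ are both means of bounded, efficiently samplable variables. So $\mathrm{poly}(n,1/\beta)$ independent draws estimate (8) to within $\beta$, except with tiny probability. ∎

## 5. The network

The network is a sum of *blocks*. Each block has its own independent uniform key in $\{0,1\}^n$.

### Main blocks

The main blocks are created in epochs $h=0,\dots,2n-1$. Put $\sigma_h^2=4^{-h}n^5$. We maintain a matrix, initially $\Sigma_0=n^5I$. Its value $\Sigma$ at the start of epoch $h$ will satisfy
$$\|\Sigma/\sigma_h^2-I\|_{\rm op}\le1/4.\tag{9}$$

At the start of the epoch, compute by a fixed algorithm a matrix $B$ with entries in $n^{-3}\mathbb Z$ that is entrywise within $n^{-3}$ of $(\Sigma/\sigma_h^2-I/4)^{1/2}$. For each column $v$ of $B$, create $n^{10}$ blocks. If such a block has overall index $t$ and key $r_t$, set
$$\alpha_t=2^{-h}n^{-11/2},\qquad w_t=n^3v+nr_t,$$
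$$g_t=\alpha_tw_t=\sigma_hn^{-5}(v+n^{-2}r_t),\qquad \Sigma_t=\Sigma_{t-1}-g_tg_t^\top.$$
The block is meant to compute $\alpha_t\phi(u_t)$, where $u_t=w_t\cdot x$. There are $T=2n^{12}$ main blocks.

We check (9) by induction, for every choice of keys. Given (9), the columns of $B$ have norms in $[0.7,1.1]$. Also $|n^{-2}r_t|\le n^{-3/2}$. The epoch therefore subtracts
$$\sigma_h^2\big(BB^\top+O(n^{-1/2})\big)=\Sigma-\sigma_h^2\big(I/4+O(n^{-1/2})\big),$$
with errors in operator norm. This gives (9) for $h+1$. For $t$ in epoch $h$ we also obtain
$$\Sigma_t\succeq\tfrac3{16}\sigma_h^2I,\qquad \tfrac12n^3\le|w_t|\le2n^3,\qquad\|\Sigma_T\|_{\rm op}\le2n^5\,2^{-4n}.\tag{10}$$

### Tail blocks

A tail block with key $r$ has direction $w=n^3e_1+nr$, a periodic step function $\Theta$, and an affine function $\ell$. It is meant to compute $\Theta(w\cdot x)\,\ell(x)$.

Put $\delta=2^{-4n}$ and $\Lambda=\operatorname{diag}(\Sigma_T,4^{-n})$. For each $i\in[n+1]$ we create two kinds of tail blocks.

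- *Gaussian blocks:* $\Theta=\psi$ and $\ell=\frac{\sqrt3}2\,2^{-j}\Lambda^{1/2}e_i$, for $0\le j<4n$.
- *Digit blocks:* $\Theta(u)=\mathbf 1[u\bmod1<\frac12]$ and $\ell=2^j\delta e_i$, for $0\le j<n$.

In all cases $|\ell|\le2^{-n}$.

### Realization by ReLUs

Let $R=n^4$. On $[-R,R]$ write $\phi(u)=\sum_\kappa\Delta_\kappa[u-\kappa]_+$. To obtain this, start from the value $0$ at $-R-1$, interpolate linearly to $\phi(-R)=-H$, and list the nonzero changes of slope. There are $O(n^8)$ terms, with $|\kappa|\le R+1$ and $1/n\le|\Delta_\kappa|\le2n$. Main block $t$ consists of the neurons
$$\operatorname{sign}(\Delta_\kappa)\,\big[\alpha_t|\Delta_\kappa|(w_t\cdot x-\kappa)\big]_+ .$$

Similarly, write $\Theta(u)=\sum_\kappa\Delta_\kappa\mathbf 1[u>\kappa]$ almost everywhere on $[-R,R]$, with $O(n^8)$ terms, $|\kappa|\le R+1$ and $|\Delta_\kappa|\le2n$. Put $\lambda_\kappa(x)=(w\cdot x-\kappa)/(4R)$. The tail block consists of the pairs
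$$[\lambda_\kappa+\Delta_\kappa\ell]_+-[\lambda_\kappa]_+ .$$

Finally, round every coefficient of every neuron to a multiple of $\delta$, with error at most $\delta$. In digit blocks, round $\lambda_\kappa$ once and then add $\Delta_\kappa\ell$, which is already on the grid.

Call the result $F$. It is computable from the keys in polynomial time and has $k=O(n^{20})$ neurons. All linear parts have norm $O(1/n)$, and all biases have absolute value at most $1/2$. Thus $F\in\mathcal C_{n,n^{21}}$.

The intended local piece of $F$ is $W(x)+U(x)$, where
$$W(x)=\sum_{t=1}^T\alpha_t\big(\psi(u_t)w_t,\ \phi(u_t)-\psi(u_t)u_t\big)+\sum_{\text{Gaussian blocks}}\psi(w\cdot x)\,\ell,$$
$$U(x)=\sum_{\text{digit blocks}}\Theta(w\cdot x)\,\ell .$$
Let $W'(x)\in\delta\mathbb Z^{n+1}$ be the actual local piece of the rounded main and Gaussian blocks.

**Lemma 8.** For all keys, except with tiny probability over $x$,
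$$J_F(x)=W'(x)+U(x)\qquad\text{and}\qquad\|W'(x)-W(x)\|_\infty\le k\delta.$$

*Proof.* We may assume $|x|\le n/2$. Then $|w\cdot x|\le R$ in every block, and rounding changes the input of each neuron by at most $n^2\delta$.

The linear part of a main neuron has norm at least $2^{-3n}$. By Gaussian anticoncentration, rounding changes whether it is active with probability at most $n^22^{-n}$.

The linear part of $\lambda_\kappa$ has norm at least $1/(8n)$. The inputs of both neurons in a tail pair are within $\mathrm{poly}(n)2^{-n}$ of $\lambda_\kappa(x)$. So, except with tiny probability, both have the sign of $w\cdot x-\kappa$. The pair then contributes $\Delta_\kappa\mathbf 1[w\cdot x>\kappa]\,\ell$ up to rounding, and exactly this in a digit block.

Take a union bound and add the rounding errors. ∎

## 6. The hybrid argument

**Proposition 9.** There is a chain of $\mathrm{poly}(n)$ experiments from $P_F$ to a distribution $Q$ that uses no keys and satisfies Theorem 2(a). Consecutive experiments are either linked or, for all key values, at tiny total variation distance.

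*Proof.* **Step 1: digit blocks.** By Lemma 8, pass to $(x,W'(x)+U(x))$. Apply Lemma 4 to each digit block in turn. This replaces $U(x)$ by an independent vector $U$ that is uniform on $\delta\{0,\dots,2^n-1\}^{n+1}$.

Define the randomized map $\Pi(x,W)=(x,\lfloor W\rfloor_\delta+U)$, where $\lfloor\cdot\rfloor_\delta$ rounds down to the grid. Shifting $U$ by $\mathrm{poly}(n)$ grid steps changes its law by a tiny amount. Hence:

$(\ast)$ Changing $W$ by at most $\mathrm{poly}(n)\delta$ changes the law of $\Pi(x,W)$ by a tiny amount.

By Lemma 8 and $(\ast)$, we may pass to $\Pi(x,W(x))$. All remaining experiments are post-processed by $\Pi$, so we describe only its argument. By $(\ast)$, that argument need only be computed to accuracy $\delta$.

**Step 2: Gaussian blocks.** By Lemma 4, and (2) with $f=1$, replace the values $\psi(w\cdot x)$ in these blocks by independent draws from $\mathcal D$.

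Lemma 5 in dimension one gives $\frac{\sqrt3}2s+\frac12\mathcal N(0,1)\simeq\mathcal N(0,1)$ for $s\sim\mathcal D$. Iterating,
$$\sum_{j=0}^{4n-1}\tfrac{\sqrt3}2\,2^{-j}s_j+\delta\,\mathcal N(0,1)\simeq\mathcal N(0,1).$$
By $(\ast)$ we may add $\delta\,\mathcal N(0,\Lambda)$ to $W$. The total contribution of the Gaussian blocks can then be replaced by $(Z,\zeta)\sim\mathcal N(0,\Lambda)$.

Given $x$, describe an affine function by its value at $x$ and its gradient. This change of coordinates is invertible and uses no keys. The sample is now
$$\Big(x,\ \ \sum_t\alpha_t\phi(u_t)+Z\cdot x+\zeta,\ \ \sum_t\psi(u_t)g_t+Z\Big).$$
By (10), $|Z\cdot x|\le\mathrm{poly}(n)2^{-2n}$ except with tiny probability. The Gaussian $\zeta$ is independent of $(x,Z)$ and has standard deviation $2^{-n}$. So we may delete $Z\cdot x$ at tiny cost.

**Step 3: main blocks.** Put $Y_t=\zeta+H\sum_{i>t}\alpha_iV_i$, and define
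$$\mathcal E_t=\Big(x,\ \ \sum_{i\le t}\alpha_i\phi(u_i)+Y_t,\ \ \sum_{i\le t}\psi(u_i)g_i+\mathcal N(0,\Sigma_t)\Big).$$
Step 2 ended at $\mathcal E_T$. The amplitudes are deterministic, so $\mathcal E_t$ depends only on $r_1,\dots,r_t$. We link $\mathcal E_t$ to $\mathcal E_{t-1}$, with $r_t$ as the unknown key.

Let $\tau=n^4H\alpha_t$. We first show that
$$Y_t\simeq\mathcal N(0,\tau^2)+Y'\tag{11}$$
for an independent, efficiently samplable $Y'$. In the last epoch $\tau\le2^{-n}$, so the Gaussian can be split off from $\zeta$.

Otherwise, $Y_t$ contains $n^{11}$ terms $(H\alpha_t/2)V_i$ from the next epoch. Let $f$ be the density of the sum of a uniform variable on $[-\frac12,\frac12]$ and an independent $\mathcal N(0,n^{-2})$ conditioned to lie in $[-\frac12,\frac12]$. Then $f\le1$ and $f$ is supported on $[-1,1]$. So each $V_i$ is an equal mixture of the densities $f$ and $1-f$ on $[-1,1]$.

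Except with tiny probability, at least $4n^{10}$ of these terms use the component $f$. Take the Gaussian parts of the first $4n^{10}$, and remove their conditioning at tiny cost. Their sum is independent of the rest and has variance $4n^{10}\cdot n^{-2}(H\alpha_t/2)^2=\tau^2$. This proves (11).

Now fix $r_1,\dots,r_{t-1}$. They determine $\Sigma_{t-1}$ and the column $v$ used by block $t$. Apply Lemma 7 with $p=n^3v$ and
$$\xi=\Sigma_{t-1}^{-1/2}g_t=\sigma_h\Sigma_{t-1}^{-1/2}\,n^{-5}(v+n^{-2}r_t).$$
By (10), $\|\sigma_h\Sigma_{t-1}^{-1/2}\|_{\rm op}\le3$. So $|\xi_0|=O(n^{-5})$ and $|\xi_i|=O(n^{-7})$ for $i\ge1$, and the lemma's hypotheses hold.

Map the lemma's output $(x,z_0,z')$ to
$$\Big(x,\ \ \sum_{i<t}\alpha_i\phi(u_i)+\tau z_0+Y',\ \ \sum_{i<t}\psi(u_i)g_i+\Sigma_{t-1}^{1/2}z'\Big).$$
This map does not use $r_t$. In the lemma's first experiment,
$$\tau z_0=\alpha_t\phi(u_t)+\mathcal N(0,\tau^2),\qquad\Sigma_{t-1}^{1/2}z'=\psi(u_t)g_t+\mathcal N(0,\Sigma_t).$$
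In its second experiment,
$$\tau z_0=H\alpha_tV+\mathcal N(0,\tau^2),\qquad\Sigma_{t-1}^{1/2}z'=\mathcal N(0,\Sigma_{t-1}).$$
By (11), the two images are $\simeq\mathcal E_t$ and $\simeq\mathcal E_{t-1}$.

**Step 4: the endpoint.** The experiment $\mathcal E_0=(x,Y_0,\mathcal N(0,n^5I))$ has independent components and uses no keys. Let $Q$ be its image after undoing the change of coordinates and applying $\Pi$.

Under $Q$ we have $|J(x)-Y_0|\le2^n\delta(\|x\|_1+1)$, which is at most $2^{-n}$ except with tiny probability. The variable $Y_0$ is a sum of independent centered uniform variables and a Gaussian, with
$$\operatorname{Var}Y_0=4^{-n}+\frac{H^2}3\sum_{h=0}^{2n-1}4^{-h}=\frac1{18\pi}+o(1).$$
It is therefore $O(1)$-subgaussian. ∎

## 7. Proofs of the theorems

### Proof of Theorem 2

Part (a) is contained in Proposition 9.

**(b)** Take $\beta=N^{-C/2}$. Let $L=\mathrm{poly}(n)$ be the number of links in the chain. Choose a link uniformly, draw its known keys, and run $10N$ trials. Except with tiny probability, this yields at least $N$ samples. Give them to the assumed distinguisher.

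By telescoping, this distinguishes the two sources with advantage at least
$$\frac1L\Big(\frac1N-N\,\mathrm{poly}(n)\,(\beta+\text{tiny})\Big).$$
Since $n\le N\le2^{\sqrt n}$, this is at least $1/(2NL)$ when $C$ is a large constant. The running time is $N^{O(1)}$. Now apply Lemma 3 with $M=10N$ and $q\beta\ge N^{C/2}$.

**(c)** Take $\beta=2^{-n/2}$. Running time plays no role here. Fix a link and its known keys, and let
$$\Phi(a,b)=2\,\mathbb E\big[f(\text{output})\,\mathbf 1_{\text{accept}}\mid a,b\big]\in[0,2].$$
Up to a tiny error, the two expectations of $f$ differ by
$$\Delta(r)=\mathbb E\,\Phi(a,r\cdot a+\eta)-\int\Phi=\sum_{j\ne0}\widehat\Phi(-jr,j)\,\mathbb E e^{2\pi ij\eta}.$$
Parseval's identity gives $\sum_j|\mathbb Ee^{2\pi ij\eta}|^2=1/(2\beta)$. The frequencies $(-jr,j)$ with $j\neq 0$ are distinct for distinct pairs $(j,r)$. By Cauchy–Schwarz and Parseval,
$$\mathbb E_r\Delta(r)^2\le2^{-n}\|\Phi\|_2^2/(2\beta)\le2^{1-n/2}.$$
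Summing along the chain proves (c). ∎

### Proof of Theorem 1

Samples of $P_F$ supply exact examples and gradients. Indeed, $F$ has at most $2^k$ local pieces, and each is constant or has gradient norm at least $\delta$. By anticoncentration, except with tiny probability, the first $N$ digits of $F(x)$ are determined by $J_F(x)$ and $N+\mathrm{poly}(n)$ digits of $x$. Appending independent Gaussian coordinates embeds the examples in any dimension $d\ge n$.

Run the learner on examples obtained from the unknown distribution, stopping it if it exceeds its time bound. Clip labels and predictions to $[-n^6,n^6]$, and estimate the squared loss on $\mathrm{poly}(n)$ fresh examples.

Under $P_F$, the clipped loss is at most $0.01$ with probability $2/3-o(1)$. Under $Q$, Theorem 2(a) shows that every hypothesis has clipped loss at least $\frac1{18\pi}-o(1)>0.017$. This gives a distinguisher with constant advantage.

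For weak learning, compare the loss with the empirical variance of the clipped labels instead. Under $Q$, no hypothesis beats the variance by more than a tiny amount. Under $P_F$, clipping changes the variance by a tiny amount. This is because $|F(x)|\le H\sum_t\alpha_t+1\le n^6$ except with tiny probability, by Lemma 8, while $|F(x)|\le k(|x|+1)$ always. So any inverse-polynomial improvement on $\operatorname{Var}F$ also gives a polynomial-time distinguisher.

Now apply Theorem 2(b) with $n=4m^2$.

- For part 1, take $d=\lceil n^{21/\epsilon}\rceil$, assuming without loss of generality that $\epsilon\le1$. Then $N$ and $q$ can be taken polynomial in $m$.
- For part 2, subexponential LWE excludes distinguishers of time $2^{cm^\gamma}$ for a small constant $c>0$. Take $d=n^{21}$ for the first claim. For the second, take $d=\lceil\exp(n^{21/K})\rceil$ with $21/K<\gamma/2$.

For part 3, take $d=n$ and answer each query with its expectation under $Q$. The queries and the final hypothesis are then independent of $F$. Suppose there are at most $2^{cn}$ queries, each of tolerance at least $2^{-cn}$, for a small constant $c$. By Theorem 2(c), Markov's inequality and a union bound, all answers are valid for $P_F$ with probability $1-o(1)$. Applying Theorem 2(c) to the rescaled clipped loss shows that the hypothesis has error above $0.01$ with probability $1-o(1)$. So the learner fails on some $F$. ∎
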